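\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\J}{\mathbb J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title[An inverse problem for relativistic strings]
{Unique recovery of Lorentzian manifolds from snapshots of relativistic strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

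\begin{abstract}
We consider the inverse problem for timelike minimal surfaces, or relativistic
strings, in a globally hyperbolic Lorentzian manifold. Closed strings are emitted
at a single event, and their positions are recorded at one instant on an
arbitrarily small screen. We prove that these snapshots determine the causal
diamond between the event and the screen up to isometry, together with the
Kalb--Ramond flux, in every dimension $n\ge3$ and with no further geometric
hypothesis. The proof uses the interaction of left-moving and right-moving waves
of finite amplitude.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the equation of motion of a relativistic string in a globally hyperbolic
Lorentzian manifold $(M,g)$ of dimension $n\ge3$,
\begin{equation}\label{eq:string}
 \nabla_a\p_bX+\tfrac12H(\p_aX,\p_bX,\cdot)^\sharp=0,
\end{equation}
subject to the constraint that $\p_aX$ and $\p_bX$ be null. Here $X=X(a,b)$ takes
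values in $M$, $\nabla$ is the Levi-Civita connection, and $H$ is a smooth
three-form, the Kalb--Ramond flux. When $H=0$, the immersed solutions are the
timelike minimal surfaces of $(M,g)$, written in null coordinates. Imagine that
strings are launched at one place and observed at another. The inverse problem is
whether such experiments determine the background in between:
\begin{equation}\label{eq:question}
 \text{equal observations for all strings}
 \quad\Longrightarrow\quad (M,g,H)\cong(\wt M,\wt g,\wt H)\ ?
\end{equation}

Motivated by Wilson loops in holography, Porrati--Rabad\'an \cite[Section 5]{PR}
asked when a metric can be reconstructed from the areas of its minimal surfaces.
In Riemannian geometry, Alexakis--Balehowsky--Nachman \cite{ABN} proved uniqueness
for three-dimensional balls which are nearly Euclidean or suitably thin.
C\^arstea--Lassas--Liimatainen--Tzou \cite{CLLT} recently treated three-manifolds
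foliated by minimal surfaces, with no curvature condition. For the recovery of a
conformal factor from finite-dimensional families of surfaces, see
\cite{BLST,ALLS}.

Less is known in Lorentzian signature. Bao--Cao--Fischetti--Keeler \cite{BCFK} gave
a partly formal uniqueness argument for regions foliated by spacelike extremal
discs, where the equation is still elliptic. For the timelike surfaces swept out by
strings, there are inversion formulas for static metrics depending on one radial
variable \cite{Ha}. Question \eqref{eq:question} is the dynamical counterpart of
the question in \cite{PR}, with the motion of the strings as data in place of their
areas. To our knowledge it has been open for general metrics, even near Minkowski
space.

In this paper, we answer \eqref{eq:question} affirmatively on every globally
hyperbolic manifold. Moreover,
\begin{enumerate}
\item[(i)] all strings are emitted at one event;
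\item[(ii)] only their positions are observed, as unparametrized point sets, on an
arbitrarily small spacelike screen;
\item[(iii)] the whole causal diamond is recovered, including its topology, the
conformal factor of the metric and the flux;
\item[(iv)] nothing is assumed about curvature, conjugate points, analyticity or
foliations by minimal surfaces.
\end{enumerate}

\subsection{Lorentzian geometry}

Our conventions are those of \cite{O}. Manifolds are smooth, connected and
time-oriented, and the signature is $(-,+,\dots,+)$.
\begin{itemize}
\item We write $x\le y$ if $x=y$ or a future-directed causal curve runs from $x$
to $y$. We write $x\ll y$ if a future-directed timelike curve does.
\item The associated futures and pasts of a set $A$ are $J^\pm(A)$ and $I^\pm(A)$.
The interior of $J^\pm(A)$ is $I^\pm(A)$.
\item A \emph{null curve} is a smooth curve whose velocity at each time is either
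future-directed null or zero. It need not be a geodesic.
\end{itemize}
We use the following standard consequences of global hyperbolicity
\cite[Chapter 14]{O}, \cite{BS}. The sets $J^\pm(x)$ are closed and the sets
$J^+(x)\cap J^-(y)$ are compact. A future-inextendible causal curve eventually
leaves every compact set. There is a temporal function, that is, a smooth function
whose differential is positive on all future-directed causal vectors.

\subsection{The string equation and local measurements}

Fix an event $p\in M$ and an orthonormal frame $e_0,\dots,e_{n-1}$ at $p$, with
$e_0$ future-directed. The frame identifies $T_pM$ with $\R^{1,n-1}$. Let
$\cN\subset\R^{1,n-1}$ be the future null cone, including the origin.

A \emph{source} is a smooth map $\ell:I\to\cN$, where $I$ is a compact interval or
$\R$. The string emitted at $p$ with source $\ell$ is the solution of
\eqref{eq:string} for $a\le b$ with
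\begin{equation}\label{eq:initial}
 X(s,s)=p,\qquad \p_bX(s,s)=\ell(s),\qquad s\in I .
\end{equation}
Thus the string is initially concentrated at $p$, and $\ell$ is its momentum
density up to a constant factor. The null constraints hold automatically, by
\eqref{eq:transport} below. As usual for strings, cusps and kinks are allowed, so
$X$ need not be an immersion. Put
\[
 \Delta[a,b]=\{(a',b'):a\le a'\le b'\le b\}.
\]
Let $\cD_\ell$ consist of the diagonal and of all $(a,b)$ such that
\eqref{eq:string}, \eqref{eq:initial} has a smooth solution on $\Delta[a,b]$. These
solutions are unique, and they define a map $X_\ell:\cD_\ell\to M$. Its image
\[
 W(\ell)=X_\ell(\cD_\ell)
\]
is the \emph{worldsheet}. Closed strings correspond to periodic sources on $\R$.

A \emph{screen} is a nonempty embedded spacelike hypersurface
$\Sigma\subset I^+(p)$ without boundary. It may be as small as we like. The
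measurement is the snapshot map
\begin{equation}\label{eq:snapshot}
 \cS:\ \ell\longmapsto W(\ell)\cap\Sigma,\qquad \ell\ \text{periodic},
\end{equation}
and the region to be recovered is the causal diamond
\[
 \D=I^+(p)\cap I^-(\Sigma).
\]

\subsection{Unique recovery of the background}

Objects attached to a second background carry a tilde. Thanks to the frames at $p$
and $\wt p$, the same sources can be used in both.

\begin{theorem}\label{thm:main}
Let $(M,g)$ and $(\wt M,\wt g)$ be globally hyperbolic of dimension $n\ge3$, with
three-forms $H,\wt H$, framed events $p,\wt p$ and screens $\Sigma,\wt\Sigma$.
Suppose that $\Psi:\Sigma\to\wt\Sigma$ is a diffeomorphism and
\begin{equation}\label{eq:data}
 \Psi(\cS(\ell))=\wt\cS(\ell)\qquad\text{for every periodic source }\ell .
\end{equation}
Then there is a diffeomorphism $\Phi:\D\to\wt\D$, preserving the time orientation,
such that
\[
 \Phi^*\wt g=g,\qquad \Phi^*\wt H=H .
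\]
\end{theorem}

For product spacetimes this gives a Riemannian statement.

\begin{corollary}\label{cor:static}
Let $M=\R\times N$ and $\wt M=\R\times\wt N$ be Lorentzian products over closed
connected Riemannian manifolds of the same dimension, at least two. Let
$H=\wt H=0$, let $p,\wt p$ lie at time $t=0$ with $e_0=\p_t$, and let the screens
lie at a time $t_0>2\max(\operatorname{diam}N,\operatorname{diam}\wt N)$. If
\eqref{eq:data} holds, then $N$ and $\wt N$ are isometric.
\end{corollary}

\begin{remark}
The region $\D$ is optimal. By \eqref{eq:causal} below, the snapshots are
unaffected if $H$ and the conformal factor of $g$ are changed away from
$\overline\D$.
\end{remark}

\begin{remark}
The dimension of the screen is optimal too. Let $M_\pm$ be the quotient of
Minkowski space by $(t,x^1,x^2,x')\mapsto(t,x^1+1,\pm x^2,x')$, with $H=0$ and
$p=0$. Take the $(n-2)$-dimensional screen $\{t=4,\ x^2=0\}\cap I^+(p)$. In both
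quotients the strings are the projections of $X(a,b)=\int_a^b\ell$, and the two
group actions agree on $\{x^2=0\}$. Hence the snapshots coincide. Both diamonds
contain the circle $\{t=2,\ x^2=0,\ x'=0\}$, so only one of them is orientable.
\end{remark}

\begin{remark}
The theorem fails for point particles. In Minkowski space, the causal geodesics
from $p$ to a small disc $\Sigma$ fill a thin cone. They do not detect a small
conformal perturbation supported in $\D$ away from the closure of that cone.
\end{remark}

\subsection{Methodologies}

The results on minimal areas in \cite{ABN,CLLT,BCFK} linearize the equation about
a given surface and solve an elliptic Calder\'on problem on it. A foliation then
serves to assemble the surfaces into a manifold. In our setting the equation is
hyperbolic and no foliation is given.

For nonlinear wave equations, Kurylev--Lassas--Uhlmann \cite{KLU} introduced the
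idea of letting waves interact so that they create a source inside the unknown
region. Using higher order linearization, they recovered the conformal class of a
causal diamond. Three-wave interactions and broken null geodesics were used in
\cite{CLOP}, and \cite{FLO} allows disjoint sources and receivers. See also
\cite{NS} for the recovery of a null form on a known Minkowski background.

We take from \cite{KLU} the idea of creating a source by interaction. Its
microlocal implementation is not available for \eqref{eq:string}. A worldsheet has
only two characteristic directions, so crossing singularities have no third
direction in which to radiate. In addition, the unknown metric enters only through
the nonlinearity, evaluated along the unknown solution. We therefore use two waves
of finite amplitude and control their interaction exactly. The steps are as follows.

\subsubsection*{Reduction to marked strings}
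For a source $\ell$ on a compact interval $[a,b]$, define the \emph{tip} of the
string by
\[
 E(\ell)=X_\ell(a,b),\qquad\text{provided }(a,b)\in\cD_\ell .
\]
A statement such as $E(\ell)=q$ always includes the assertion that $E(\ell)$ is
defined. A snapshot does not show which point of the string has reached the screen.
We recover this information by transversality in Proposition \ref{prop:marked}.
This reduces Theorem \ref{thm:main} to the following version.

\begin{theorem}\label{thm:marked}
The conclusion of Theorem \ref{thm:main} holds if \eqref{eq:data} is replaced by
the condition that, for all $q\in\Sigma$ and all sources $\ell$ on compact
intervals,
\begin{equation}\label{eq:marked}
 E(\ell)=q\quad\Longleftrightarrow\quad \wt E(\ell)=\Psi(q).
\end{equation}
\end{theorem}

\subsubsection*{The linearization on the screen}
We differentiate \eqref{eq:marked} along families of sources whose tips stay on
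$\Sigma$. This determines the velocities of the strings at the screen. See
Proposition \ref{prop:velocity}.

\subsubsection*{The $2$-wave interaction}
Suppose that $E(\ell)=x\in\D$. By prolonging $\ell$ at its two ends, we send a
left-moving and a right-moving wave which meet at $x$ and produce any desired
characteristic data there. We choose these data so that a whole arc of the string
later collapses to one point of the screen. Backward uniqueness from this arc shows
that $\wt E(\ell)$ depends only on $x$, which defines $\Phi(x)$. See Proposition
\ref{prop:bijection}. The underlying principle, that controllability and
observability together identify a state space, is familiar from realization theory
\cite{Su}.

\subsubsection*{The recovery of the metric and the flux}
The map $\Phi$ takes strings to strings. Since their two null directions at a point
are arbitrary, $\Phi$ preserves the light cones and the coefficients of
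\eqref{eq:string}. See Proposition \ref{prop:isometry}.

\medskip
The argument thus follows the chain
\[
 \text{snapshots}\ \longrightarrow\ \text{tips}\ \longrightarrow\
 \text{velocities}\ \longrightarrow\ \text{points of }\D\ \longrightarrow\ (g,H).
\]

\subsection{Structure of the paper}
Section \ref{sec:prelim} develops the forward theory. Section \ref{sec:marked}
contains the reduction to Theorem \ref{thm:marked}, which is then proved in
Sections \ref{sec:velocity}--\ref{sec:metric}.

\section{Preliminaries}\label{sec:prelim}

The Cauchy problem for wave maps in $1+1$ dimensions goes back to Gu \cite{Gu}, and
M\"uller \cite{Mu} solved it globally for strings in globally hyperbolic manifolds.
We need variants with a flux, with degenerate initial data and with a prescribed
characteristic, so we include the arguments.

\subsection{Transport along characteristics}

As is customary \cite{CZ}, we regard $H$ as torsion and set
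\[
 \nabla^\pm_YZ=\nabla_YZ\pm\tfrac12H(Y,Z,\cdot)^\sharp .
\]
Both connections preserve $g$. Every smooth map of two variables satisfies
\begin{equation}\label{eq:swap}
 \nabla^+_a\p_bX=\nabla^-_b\p_aX,
\end{equation}
and \eqref{eq:string} says that the two sides vanish.

For $X=X_\ell$, let $\Pi(a,b):T_pM\to T_{X(a,b)}M$ be the $\nabla^+$-parallel
transport along $X(\cdot,b)$, starting from $(b,b)$. Let $\Pi'(a,b)$ be the
$\nabla^-$-parallel transport along $X(a,\cdot)$, starting from $(a,a)$. These maps
are linear isometries preserving the time orientation. Since $X$ is constant on the
diagonal, $\p_aX(s,s)=-\ell(s)$. Therefore
\begin{equation}\label{eq:transport}
 \p_bX(a,b)=\Pi(a,b)\ell(b),\qquad \p_aX(a,b)=-\Pi'(a,b)\ell(a).
\end{equation}
In particular, $\p_bX$ and $-\p_aX$ are future-directed null or zero, and
\begin{equation}\label{eq:causal}
 p\le X(a',b')\le X(a,b)\qquad\text{for }(a',b')\in\Delta[a,b].
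\end{equation}
The two ends of a source can be exchanged by \emph{reflection}: the map
$(a,b)\mapsto X_\ell(-b,-a)$ is the string with source $\ell(-\,\cdot)$ in the
background $(g,-H)$.

Lengths and norms refer to an auxiliary Riemannian metric for which the frame at
$p$ is orthonormal.

\begin{lemma}\label{lem:apriori}
For every compact $K\subset M$ there is $\Lambda\ge1$ such that each null curve in
$K$ has length at most $\Lambda$, and $\nabla^\pm$-parallel transport along it, in
either direction, has norm at most $\Lambda$.
\end{lemma}

\begin{proof}
Let $t$ be a temporal function. By compactness, $|w|\le C\,dt(w)$ for all
future-directed causal vectors $w$ over $K$. This bounds the length. The
connections $\nabla^\pm$ differ from the auxiliary Riemannian connection by tensors
which are bounded on $K$. Gr\"onwall's inequality then bounds the transport.
\end{proof}

\subsection{Characteristic problems}

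In a chart, \eqref{eq:string} reads $\p_a\p_bX=F$, where $F=F(X,\p_aX,\p_bX)$ is
smooth and bilinear in the derivatives. We use three classical problems for this
equation.
\begin{itemize}
\item[(G)] On a coordinate rectangle, $X$ is prescribed on two adjacent sides.
\item[(C)] On $\Delta[a,b]$, the data \eqref{eq:initial} are prescribed.
\item[(D)] On $\Delta[a,b]$, the curve $X(a,\cdot)$ is prescribed, and $X=p$ on the
diagonal.
\end{itemize}
With the relevant corner at the origin, they are equivalent to the respective
integral equations
\begin{align}
 X(a,b)&=X(a,0)+X(0,b)-X(0,0)+\int_0^a\!\!\int_0^bF\,db'\,da',\notag\\
 X(a,b)&=p+\int_a^b\ell-\iint_{\Delta[a,b]}F,\label{eq:integral}\\
 X(a,b)&=p+X(0,b)-X(0,a)+\int_0^a\!\!\int_a^bF\,db'\,da'.\notag
\end{align}
Picard iteration in $C^1$ gives the following standard facts; compare
\cite[Chapter V]{CH}. For a compact $K\subset M$ and $m>0$, there is $h>0$ such
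that each problem has a unique solution on any cell of side at most $h$, provided
the prescribed values lie in $K$ and the prescribed first derivatives are bounded
by $m$. Here solutions are $C^1$ with a continuous mixed derivative. They depend
continuously on the data in $C^1$. They are smooth when the data are smooth, jointly
in any finite number of parameters.

We cut larger domains into such cells by lines $a=s_i$ and $b=s_i$. Uniqueness for
(G), (C) and (D) on domains of any size follows cell by cell. Solutions constructed
cell by cell fit together in $C^1$. Indeed, on a dividing line the transversal
derivatives from the two sides are parallel fields with the same initial value.
Moving the dividing lines shows that the resulting solution is smooth.

\begin{lemma}\label{lem:wellposed}
Give the sources on a fixed compact interval the topology of uniform convergence.
\begin{itemize}
\item[(i)] The domain of $E$ is open, and $E$ is continuous. For a smooth
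finite-dimensional family of sources in this domain, $X_\ell$ depends smoothly on
the parameters.
\item[(ii)] For every $y\in M$, the set $\{\ell:E(\ell)\le y\}$ is closed.
\end{itemize}
\end{lemma}

\begin{proof}
We solve (C) on the diagonal cells, and then (G) on the rectangular cells in the
order of their distance from the diagonal.

For (i), choose the grid according to a compact neighbourhood of $W(\ell)$ and a
strict bound for the derivatives of $X_\ell$. By induction over the cells, a nearby
source produces $C^1$-close data on each cell, so the local theory applies.

For (ii), let $\ell_k\to\ell$ with $E(\ell_k)\le y$. By \eqref{eq:causal}, the
strings $X_{\ell_k}$ lie in the compact set $K=J^+(p)\cap J^-(y)$. Their
derivatives are uniformly bounded, by \eqref{eq:transport} and Lemma
\ref{lem:apriori}. Choose the grid according to $K$ and this bound. Inductively, the
data for $\ell$ on each cell are $C^1$ limits of those for $\ell_k$, so they obey
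the same bounds. Hence the problem on that cell is solvable and the solutions
converge. In the end $E(\ell)=\lim E(\ell_k)\in K$.
\end{proof}

After an affine change of variable, the lemma also applies when the interval
varies. An open and closed argument then gives the following \emph{continuation
principle}. Suppose that a continuous path of pairs $(a,b)$, with $[a,b]\subset I$,
starts in $\cD_\ell$. If there is $y\in M$ such that $X_\ell(a,b)\le y$ at every
point of the path which belongs to $\cD_\ell$, then the whole path lies in
$\cD_\ell$.

\begin{lemma}\label{lem:reparam}
Let $\ell$ be a source on $[a,b]$. In the following identities for $E$, if one side
is defined then so is the other.
\begin{itemize}
\item[(i)] If $\phi:[c,d]\to[a,b]$ is smooth, nondecreasing and onto, and
$\ell^\phi=\phi'\cdot(\ell\circ\phi)$, then $E(\ell^\phi)=E(\ell)$. Moreover,
$W(\ell^\phi)=W(\ell)$.
\item[(ii)] If $\ell$ vanishes outside $[a',b']\subset[a,b]$, then
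$E(\ell)=E(\ell|_{[a',b']})$.
\end{itemize}
\end{lemma}

\begin{proof}
If $E(\ell)$ is defined, then $X_\ell\circ(\phi\times\phi)$ is the string with
source $\ell^\phi$. Conversely, suppose that $E(\ell^\phi)$ is defined. Whenever
$X_\ell(a,\phi(s))$ is defined, it equals $X_{\ell^\phi}(c,s)\le E(\ell^\phi)$. The
continuation principle shows that $E(\ell)$ is defined. Applying this to
subintervals gives the equality of the worldsheets.

For (ii), enlarge $[a',b']$ continuously to $[a,b]$. By \eqref{eq:transport} the
tip does not move as long as it is defined, so the continuation principle applies
again.
\end{proof}

Call a source on a compact interval \emph{flat} if it vanishes to infinite order at
both ends. Call a null curve flat if its velocity does so. Flat objects can be
concatenated smoothly. We fix a smooth bijection $\phi_0:[0,1]\to[0,1]$ whose
derivative is positive on $(0,1)$ and vanishes to infinite order at $0$ and $1$.
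Reparametrization by $\phi_0$ makes any source or null curve on $[0,1]$ flat.

\subsection{Prescribed characteristics and broken geodesics}

Every null curve from $p$ is a characteristic of an emitted string.

\begin{lemma}\label{lem:steer}
Let $c:[a,b]\to M$ be a null curve with $c(a)=p$. There is a unique source $\ell$
on $[a,b]$ such that $X_\ell(a,\cdot)=c$. If $c$ depends smoothly on parameters,
then so does $\ell$.
\end{lemma}

\begin{proof}
It suffices to solve (D) and put $\ell(s)=\p_bX(s,s)$. Take a grid
$a=s_0<\dots<s_N=b$, and treat the rows $s_{j-1}\le b'\le s_j$ in increasing order.
In each row, start from the side $a'=a$ and solve (G) on the successive rectangles.
Finish the row by solving (D) on $\Delta[s_{j-1},s_j]$.

We check that the data remain bounded independently of the grid. If $(a',b')$ lies
in the region already constructed, then so do the coordinate segments joining it to
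$(a,b')$ and to $(a',a')$. Along the first segment, $\p_bX(a',b')$ is obtained by
parallel transport from $\dot c(b')$. Along the second, $-\p_aX(a',b')$ is obtained
by parallel transport from $\p_bX(a',a')$. Hence both vectors are future-directed
null or zero, and
\[
 p\le X(a',b')\le c(b')\le c(b).
\]
Thus $X$ stays in $K=J^+(p)\cap J^-(c(b))$. Lemma \ref{lem:apriori} gives
\[
 |\p_bX|\le\Lambda\sup|\dot c|,\qquad |\p_aX|\le\Lambda^2\sup|\dot c| .
\]
With a sufficiently fine grid, the construction therefore covers $\Delta[a,b]$.
Uniqueness and smooth dependence follow cell by cell.
\end{proof}

The null curves which we prescribe are reparametrized broken geodesics.

\begin{lemma}\label{lem:broken}
If $x\le y$, there is a flat null curve from $x$ to $y$. If $x\in I^+(p)$, there is
a smooth family of null curves $c_y$ from $p$ to $y$, defined for all $y$ near $x$.
\end{lemma}

\begin{proof}
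Take a future-inextendible null geodesic from $x$, and let $z$ be its last point in
the compact set $J^+(x)\cap J^-(y)$. Then $z\in J^-(y)\setminus I^-(y)$. Hence
$z=y$, or a null geodesic joins $z$ to $y$ \cite[Corollary 14.5]{O}. Reparametrize
the two pieces by $\phi_0$ and concatenate them.

For the second claim, choose a frame of future-directed null vector fields near
$x$, with flows $\psi^1,\dots,\psi^n$. For small $\delta>0$, the point
$x'=\psi^1_{-\delta}\circ\dots\circ\psi^n_{-\delta}(x)$ lies in $I^+(p)$. Moreover,
\[
 (t_1,\dots,t_n)\longmapsto\psi^n_{t_n}\circ\dots\circ\psi^1_{t_1}(x')
\]
is a local diffeomorphism near $(\delta,\dots,\delta)$, which it maps to $x$. Follow
a fixed flat null curve from $p$ to $x'$, and then the $n$ flow lines, each
reparametrized by $\phi_0$.
\end{proof}

In particular, every point of $J^+(p)$ is the tip of a string with a flat source on
$[0,1]$.

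\section{The reduction to marked strings}\label{sec:marked}

The aim of this section is to read off the tips of strings from the snapshots.

\begin{proposition}\label{prop:marked}
Condition \eqref{eq:data} implies \eqref{eq:marked}.
\end{proposition}

We shall close up a given arc in all possible ways. The points common to all the
resulting worldsheets turn out to be those produced by the arc alone.

\subsection{The first order linearization}

\begin{lemma}\label{lem:variation}
For every compact $K\subset M$ and $m>0$ there is $C_0$ with the following
property. Let $\ell_\theta$ be a smooth family of sources on $[a,b]$ such that
$E(\ell_0)$ is defined, $W(\ell_0)\subset K$ and $|\ell_0|\le m$. If
$\dot\ell=\p_\theta\ell_\theta|_{\theta=0}$ is supported in $[b-\e,b]$, where
$0<\e\le\min(1,b-a)$, then
\[
 \Big|\Pi(a,b)^{-1}\p_\theta E(\ell_\theta)\big|_{\theta=0}-\int_a^b\dot\ell\,\Big|
 \le C_0\,\e\int_a^b|\dot\ell|.
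\]
\end{lemma}

\begin{proof}
All quantities are evaluated at $\theta=0$, and constants depend only on $K$, $m$
and the background. Put
\[
 V=\p_\theta X,\qquad U=\Pi^{-1}V,\qquad \mu(b')=\sup_{a\le a'\le b'}|U(a',b')| .
\]
For a fixed $w\in T_pM$ we have $\nabla_a^+(\Pi w)=0$. If $R^+$ denotes the
curvature of $\nabla^+$, with
$R^+(Y,Z)=[\nabla^+_Y,\nabla^+_Z]-\nabla^+_{[Y,Z]}$, it follows that
\[
 \nabla^+_a\nabla^+_\theta(\Pi w)=R^+(\p_aX,V)\Pi w,\qquad
 \nabla^+_a\nabla^+_b(\Pi w)=R^+(\p_aX,\p_bX)\Pi w .
\]
On the diagonal, $X=p$ and $\Pi=\mathrm{id}$ for all $\theta$. Hence
$\nabla^+_\theta(\Pi w)$ and $\nabla^+_b(\Pi w)=(\nabla^+_a+\nabla^+_b)(\Pi w)$
vanish there. Integrating in $a$, and using Lemma \ref{lem:apriori} and
$|\p_bX|\le\Lambda m$, we obtain at $(a',b')$
\[
 |\nabla^+_\theta(\Pi w)|\le C\mu(b')|w|,\qquad |\nabla^\pm_b(\Pi w)|\le C|w| .
\]
By \eqref{eq:swap} in the variables $(\theta,b)$, and by \eqref{eq:transport},
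\[
 \nabla^-_b(\Pi U)=\nabla^+_\theta\p_bX=\Pi\dot\ell+(\nabla^+_\theta\Pi)\ell_0 .
\]
Consequently,
\begin{equation}\label{eq:U}
 |\p_bU(a',b')-\dot\ell(b')|\le C\mu(b').
\end{equation}
Since $U$ vanishes on the diagonal, $\mu(b')\le\int_a^{b'}(|\dot\ell|+C\mu)$.
Gr\"onwall's inequality gives $\mu=0$ on $[a,b-\e]$ and
$\mu\le e^{C}\int|\dot\ell|$ on $[b-\e,b]$. Now integrate \eqref{eq:U} along
$a'=a$.
\end{proof}

\subsection{Closed strings avoiding a point}

\begin{lemma}\label{lem:avoid}
Let $\ell$ be a flat source on $[0,1]$, and let $y\in I^+(p)\setminus W(\ell)$.
Then $\ell$ extends to a periodic source $\ell_*$ with $y\notin W(\ell_*)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: a reference extension.} Let $K=J^+(p)\cap J^-(y)$ and
$m=\max(\sqrt2,\sup|\ell|)$. Take $\Lambda$ from Lemma \ref{lem:apriori}, and take
$C_0$ from Lemma \ref{lem:variation}, valid for both $H$ and $-H$. By
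\eqref{eq:transport} and \eqref{eq:causal}, every source $\ell'$ satisfies
\begin{equation}\label{eq:length}
 X_{\ell'}(a,b)=y\quad\Longrightarrow\quad\int_a^b|\ell'|\le\Lambda^2 .
\end{equation}
Fix $\kappa>\sqrt2\,C_0$ and put
\[
 k(s)=e_0+\cos(\kappa s)e_1+\sin(\kappa s)e_2 .
\]
Choose $P>1$ and a smooth function $\rho$ on $[1,P]$, vanishing to infinite order
at both ends, with $0<\rho\le1$ on $(1,P)$ and $\int\rho>\Lambda^2$. Let $\ell_0$ be
the $P$-periodic source equal to $\ell$ on $[0,1]$ and to $\rho k$ on $[1,P]$. Set
\[
 G=(1,P)+P\Z,\qquad Z=\{(a,b):0\le a\le P,\ X_{\ell_0}(a,b)=y\}.
\]

Let $(a,b)\in Z$. By \eqref{eq:length}, $b-a<P$ and $[a,b]$ contains no component
of $G$. On the other hand, $[a,b]$ meets $G$, because $y\notin W(\ell)$. Hence
$a\in G$ or $b\in G$. Also $a<b$, because $y\ne p$. By Lemma \ref{lem:wellposed},
$Z$ is compact.

\textbf{Step 2: surjectivity of the linearization.} Consider the variations
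$e^{\theta\chi A}\ell_0$, where $A\in\mathfrak{so}(1,n-1)$ and $\chi$ is a smooth
$P$-periodic function supported in $G$. They are periodic sources extending $\ell$.
We claim that, for each $(a,b)\in Z$, the resulting vectors
$\p_\theta X(a,b)|_{\theta=0}$ span $T_yM$.

We treat the case $b\in G$; the other follows by reflection. After translating by a
period, $b\in(1,P)$. If the claim fails, there is $\nu\ne0$ in $T_pM$ such that
$\Pi(a,b)\nu$ is $g$-orthogonal to all these vectors. Let $s<b$ be close to $b$, and
let $w$ be $g$-orthogonal to $k(s)$. Choose $z$ with $g(z,\ell_0(s))=1$, and define
\[
 Av=g(z,v)w-g(w,v)z .
\]
Then $A\in\mathfrak{so}(1,n-1)$ and $A\ell_0(s)=w$. Let $\chi\ge0$ approximate the
periodic delta function at $s$. Since $b-a<P$, only the bump at $s$ meets $[a,b]$.
In the limit, Lemma \ref{lem:variation} yields
\begin{equation}\label{eq:nu}
 |g(\nu,w)|\le C_0(b-s)\,|\nu|\,|w|\qquad\text{for all }w\perp k(s).
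\end{equation}
Letting $s\to b$, we see that $\nu$ is orthogonal to $k(b)^\perp$. So we may take
$\nu=k(b)$. With $w=k'(s)/\kappa$, inequality \eqref{eq:nu} becomes
\[
 |\sin\kappa(b-s)|\le\sqrt2\,C_0(b-s).
\]
For $s$ near $b$ this contradicts the choice of $\kappa$.

\textbf{Step 3: transversality.} By compactness of $Z$, finitely many variations
suffice. Thus there is a family
\[
 \ell_\theta=\exp\Big(\sum_{j=1}^N\theta_j\chi_jA_j\Big)\ell_0,\qquad\theta\in\R^N,
\]
such that $(\theta,a,b)\mapsto X_{\ell_\theta}(a,b)$ is a submersion on an open
neighbourhood $O$ of $\{0\}\times Z$. The preimage of $y$ in $O$ is a submanifold of
dimension $N+2-n<N$. Its projection to $\R^N$ has measure zero.

For small $\theta$, every solution of $X_{\ell_\theta}(a,b)=y$ with $0\le a\le P$
satisfies $(\theta,a,b)\in O$. Indeed, $b-a<P$ by \eqref{eq:length}, and Lemma
\ref{lem:wellposed} shows that any limit of such solutions as $\theta\to0$ lies in
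$Z$. We may therefore take $\ell_*=\ell_\theta$ for almost any small $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:marked}]
Let $\ell$ be a flat source on $[0,1]$. By Lemma \ref{lem:avoid},
\[
 W(\ell)\cap\Sigma=\bigcap_{\ell_*}\cS(\ell_*),
\]
where $\ell_*$ runs over the periodic sources extending $\ell$. The same holds in
$\wt M$. Hence \eqref{eq:data} gives
\begin{equation}\label{eq:arcs}
 \Psi(W(\ell)\cap\Sigma)=\wt W(\ell)\cap\wt\Sigma .
\end{equation}
By Lemma \ref{lem:reparam}, this holds for all sources on compact intervals.

Now let $\ell$ be a source on $[a,b]$ with $E(\ell)=q\in\Sigma$. By
\eqref{eq:arcs}, $\wt X_\ell(a',b')=\Psi(q)$ for some $[a',b']\subset[a,b]$.
Applying \eqref{eq:arcs} to $\ell|_{[a',b']}$, we find $[a'',b'']\subset[a',b']$
with $X_\ell(a'',b'')=q$. The coordinate path from $(a'',b'')$ through $(a,b'')$ to
$(a,b)$ is mapped by $X_\ell$ to a future-directed causal loop, which must be
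constant. By \eqref{eq:transport}, $\ell$ vanishes outside $[a'',b'']$. Lemma
\ref{lem:reparam}(ii) gives $\wt E(\ell)=\wt X_\ell(a',b')=\Psi(q)$. The converse
implication is symmetric.
\end{proof}

\section{The linearization on the screen}\label{sec:velocity}

This section shows that positions on the screen determine velocities. For
$q\in\Sigma$, let
\[
 L_q:T_qM\to T_{\Psi(q)}\wt M
\]
be the linear map which equals $d\Psi$ on $T_q\Sigma$ and sends the future unit
normal of $\Sigma$ to that of $\wt\Sigma$. It does not depend on any source.

\begin{proposition}\label{prop:velocity}
Assume \eqref{eq:marked}. If $\ell$ is a source on $[a,b]$ with
$E(\ell)=q\in\Sigma$, then
\[
 \p_b\wt X_\ell(a,b)=L_q\,\p_bX_\ell(a,b).
\]
\end{proposition}

\begin{proof}
If $\ell(b)=0$, both sides vanish. Assume that $\ell(b)\ne0$, and abbreviate
$\Pi=\Pi(a,b)$ and $\wt\Pi=\wt\Pi(a,b)$. By \eqref{eq:transport}, it suffices to
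show that $\wt\Pi\,\Pi^{-1}=L_q$.

Fix $w\in\cN\setminus\{0\}$. We shorten $\ell$ by an amount $\sigma\ge0$ and append
a segment of size $\tau\ge0$ in the direction $w$. More precisely, put
$\phi_\sigma=a+(b-\sigma-a)\phi_0$ and
\[
 \ell_{\sigma,\tau}(s)=
 \begin{cases}
  \phi_\sigma'(s)\,\ell(\phi_\sigma(s)),&0\le s\le1,\\
  \tau\,\phi_0'(s-1)\,w,&1\le s\le2 .
 \end{cases}
\]
This is a smooth family of sources. By Lemmas \ref{lem:wellposed} and
\ref{lem:reparam}, the map $f(\sigma,\tau)=E(\ell_{\sigma,\tau})$ is defined and
smooth for small $\sigma,\tau\ge0$, and $f(\sigma,0)=X_\ell(a,b-\sigma)$.

By \eqref{eq:transport}, the curve $s\mapsto X_{\ell_{0,\tau}}(0,s)$, $1\le s\le2$,
starts at $q$ and has velocity $\tau\phi_0'(s-1)\Pi_\tau(0,s)w$, where $\Pi_\tau$ is
the transport for the source $\ell_{0,\tau}$. Parallel transport is invariant under
reparametrization, so $\Pi_0(0,s)=\Pi$ for $s\ge1$. Therefore
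\begin{equation}\label{eq:df}
 \p_\sigma f(0,0)=-\Pi\ell(b),\qquad \p_\tau f(0,0)=\Pi w .
\end{equation}
The same formulas hold in $\wt M$.

Let $r$ be a local defining function of $\Sigma$ near $q$. Since $\Sigma$ is
spacelike, $dr$ has the same strict sign on all future-directed null vectors at $q$.
Thus
\[
 \lambda=\frac{dr(\Pi w)}{dr(\Pi\ell(b))}>0 .
\]
The implicit function theorem gives a function
$\sigma(\tau)=\lambda\tau+O(\tau^2)$ with $f(\sigma(\tau),\tau)\in\Sigma$ for small
$\tau\ge0$. By \eqref{eq:marked},
$\wt f(\sigma(\tau),\tau)=\Psi(f(\sigma(\tau),\tau))$. Differentiating at $\tau=0$
and using \eqref{eq:df}, we get
\[
 \wt\Pi\big(w-\lambda\ell(b)\big)=d\Psi\,\Pi\big(w-\lambda\ell(b)\big).
\]
The vector $\Pi(w-\lambda\ell(b))$ is the projection of $\Pi w$ onto $T_q\Sigma$
along $\Pi\ell(b)$. Since $\cN$ spans $T_pM$, these vectors span $T_q\Sigma$. Hence
$\wt\Pi\,\Pi^{-1}=d\Psi$ on $T_q\Sigma$. As $\wt\Pi\,\Pi^{-1}$ is an isometry
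preserving the time orientation, it also matches the future unit normals.
\end{proof}

\section{The $2$-wave interaction}\label{sec:interaction}

We now identify the points of the two diamonds. Put $\J=J^+(p)\cap J^-(\Sigma)$, so
that $\D$ is the interior of $\J$.

\begin{proposition}\label{prop:bijection}
Assume \eqref{eq:marked}. There is a bijection $\Phi:\J\to\wt\J$ such that, for all
$x\in\J$ and all sources $\ell$ on compact intervals,
\begin{equation}\label{eq:Phi}
 E(\ell)=x\quad\Longleftrightarrow\quad\wt E(\ell)=\Phi(x).
\end{equation}
\end{proposition}

The proof uses two lemmas. The first says that the characteristic data issuing from
a tip can be chosen freely, however that tip was reached.

\begin{lemma}\label{lem:twowave}
Let $\ell$ be a flat source on $[0,1]$ with $E(\ell)=x$. Let
$c_\pm:[0,1]\to M$ be flat null curves starting at $x$. Then $\ell$ extends to a
source on $[-1,2]$ such that
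\[
 X_\ell(0,1+s)=c_+(s),\qquad X_\ell(-s,1)=c_-(s),\qquad 0\le s\le1 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:transport}, $X_\ell(0,\cdot)$ is a flat null curve from $p$ to $x$.
Concatenate it with $c_+$ and apply Lemma \ref{lem:steer}. This gives a source on
$[0,2]$ satisfying the first identity. It agrees with $\ell$ on $[0,1]$, by the
uniqueness in that lemma. By reflection, there is also an extension to $[-1,1]$
satisfying the second identity. The two extensions together form a source on
$[-1,2]$. Both identities persist, since $X_\ell(a,b)$ depends only on
$\ell|_{[a,b]}$.
\end{proof}

The second lemma supplies characteristic data which make the string collapse. Let
\[
 T=\{(a,b):a\le0,\ b\ge1,\ b-a\le2\},\qquad \Gamma=T\cap\{b-a=2\}.
\]
This is a triangle with vertex $(0,1)$ and opposite side $\Gamma$.

\begin{lemma}\label{lem:collapse}
Let $x\le q$. There is a smooth solution $Y:T\to J^-(q)$ of \eqref{eq:string} with
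\[
 Y(0,1)=x,\qquad Y|_\Gamma=q,
\]
such that $s\mapsto Y(0,1+s)$ and $s\mapsto Y(-s,1)$ are flat null curves on
$[0,1]$.
\end{lemma}

\begin{proof}
Apply Section \ref{sec:prelim} to $(M,g,-H)$, with the time orientation reversed and
with $q$ as the emitting event. We obtain a string $Z$ on $\Delta[0,1]$ with a flat
past-directed source and with tip $x$. Put
\[
 Y(a,b)=Z(b-1,a+1).
\]
This substitution maps $T$ onto $\Delta[0,1]$, maps $\Gamma$ onto the diagonal and
fixes $(0,1)$. It exchanges the two variables, so it restores the sign of $H$. The
remaining properties follow from \eqref{eq:transport} and \eqref{eq:causal} for $Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bijection}]
Fix $x\in\J$. Choose once and for all a point $q\in\Sigma$ with $x\le q$, and a
solution $Y$ as in Lemma \ref{lem:collapse}.

Let $\ell$ be any flat source on $[0,1]$ with $E(\ell)=x$. Such sources exist by
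Lemmas \ref{lem:reparam}--\ref{lem:broken}. Use Lemma \ref{lem:twowave} to extend it
to $[-1,2]$, so that $X_\ell=Y$ on the two sides of $T$ which meet at $(0,1)$.

If $(a,b)\in T\cap\cD_\ell$, then $X_\ell$ and $Y$ solve the same problem (G) on
$[a,0]\times[1,b]$. Hence $X_\ell(a,b)=Y(a,b)\le q$. The continuation principle,
applied to segments issuing from $(0,1)$, gives
\[
 T\subset\cD_\ell,\qquad X_\ell|_T=Y .
\]

In particular, $X_\ell=q$ on $\Gamma$. Apply \eqref{eq:marked} and Proposition
\ref{prop:velocity} to $\ell|_{[a,b]}$ for each $(a,b)\in\Gamma$. We find that
$\Gamma\subset\wt\cD_\ell$ and
\begin{equation}\label{eq:cauchy}
 \wt X_\ell=\Psi(q),\qquad \p_b\wt X_\ell=L_q\,\p_bY\qquad\text{on }\Gamma .
\end{equation}
Each point of $T$ lies in $\Delta[a,b]$ for some $(a,b)\in\Gamma$, so $\wt X_\ell$
is defined on all of $T$. After the substitution in Lemma \ref{lem:collapse},
\eqref{eq:cauchy} is a problem of type (C), and it has at most one solution on $T$.
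Its data involve only $q$ and $Y$. Therefore $\wt X_\ell|_T$ is independent of
$\ell$, and we may define
\[
 \Phi(x)=\wt X_\ell(0,1).
\]
By \eqref{eq:causal}, $\wt p\le\Phi(x)\le\Psi(q)$, so $\Phi(x)\in\wt\J$. By Lemma
\ref{lem:reparam}, the forward implication in \eqref{eq:Phi} holds for all sources.

Exchanging the two backgrounds gives a map $\wt\J\to\J$ with the analogous property.
Since every point of $\J$ and of $\wt\J$ is a tip, the two maps are mutually inverse.
\end{proof}

\section{The recovery of the metric and the flux}\label{sec:metric}

It remains to show that the bijection $\Phi$ preserves the geometry.

\begin{proposition}\label{prop:isometry}
The map $\Phi$ of Proposition \ref{prop:bijection} restricts to a diffeomorphism
$\D\to\wt\D$ which preserves the time orientation and satisfies $\Phi^*\wt g=g$ and
$\Phi^*\wt H=H$.
\end{proposition}

\begin{proof}
\textbf{Step 1: smoothness.} Let $x\in\D$. Lemmas \ref{lem:steer} and
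\ref{lem:broken} give a smooth family of sources $\ell_y$ with $E(\ell_y)=y$ for $y$
near $x$. Then $\Phi(y)=\wt E(\ell_y)$, which is smooth by Lemma
\ref{lem:wellposed}. By invariance of domain, $\Phi(\D)$ is open. Hence it lies in
the interior $\wt\D$ of $\wt\J$. The same argument applies to $\Phi^{-1}$, so
$\Phi:\D\to\wt\D$ is a diffeomorphism.

\textbf{Step 2: light cones and connections.} Consider the difference tensor
\[
 Q=\Phi^*\wt\nabla^+-\nabla^+\qquad\text{on }\D .
\]
Let $x\in\D$, and let $v,w\in T_xM$ be short future-directed null vectors. Take a
flat source with tip $x$, and apply Lemma \ref{lem:twowave} with
\[
 c_-(s)=\exp_x(\phi_0(s)v),\qquad c_+(s)=\exp_x(\phi_0(s)w).
\]
Near $(0,1)$, the resulting string $X$ is defined and takes values in $\D$. By
\eqref{eq:Phi}, $\wt X=\Phi\circ X$ there. Both maps solve their string equations
and satisfy the null constraints. Therefore
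\begin{equation}\label{eq:Q}
 Q(\p_aX,\p_bX)=0,\qquad (\Phi^*\wt g)(\p_bX,\p_bX)=0 .
\end{equation}
At $(-s,1+s)$, the vectors $\p_bX$ and $-\p_aX$ are obtained from $\dot c_+(s)$ and
$\dot c_-(s)$ by parallel transport along curves whose lengths tend to zero with
$s$. Hence
\[
 \frac{\p_bX(-s,1+s)}{\phi_0'(s)}\to w,\qquad
 \frac{\p_aX(-s,1+s)}{\phi_0'(s)}\to-v\qquad\text{as }s\to0+ .
\]
Passing to the limit in \eqref{eq:Q} gives $Q(v,w)=0$ and $(\Phi^*\wt g)(w,w)=0$.
The same limit shows that $d\Phi(w)$ is future-directed.

Null vectors span $T_xM$, so $Q=0$. A quadratic form vanishing on the null cone of
$g$ is a multiple of $g$. Thus $\Phi^*\wt g=\Omega g$ for a smooth function
$\Omega$. Since $\nabla^+=\Phi^*\wt\nabla^+$ preserves both $g$ and $\Omega g$, we
have $d\Omega=0$.

\textbf{Step 3: the scale.} Take a source $\ell$ on $[0,1]$ such that $z=\int\ell$
is timelike. For small $\e\ge0$, put
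\[
 \gamma(\e)=E(\e\ell),\qquad\wt\gamma(\e)=\wt E(\e\ell).
\]
These are smooth curves starting at $p$ and $\wt p$. The term $F$ in
\eqref{eq:integral} is $O(\e^2)$, so both curves have initial velocity $z$ in the
given frames. For small $\e>0$ we therefore have $\gamma(\e)\in\D$ and
$\wt\gamma(\e)=\Phi(\gamma(\e))$. It follows that
\[
 \Omega(\gamma(\e))=
 \frac{\wt g(\wt\gamma'(\e),\wt\gamma'(\e))}{g(\gamma'(\e),\gamma'(\e))}
 \longrightarrow1\qquad\text{as }\e\to0+ .
\]
Let $x\in\D$. As $I^-(x)$ is a neighbourhood of $p$, we have $\gamma(\e)\ll x$ for
small $\e>0$. A timelike curve from $\gamma(\e)$ to $x$ lies in $\D$, so
$\Omega(x)=\Omega(\gamma(\e))$. Hence $\Omega=1$, that is, $\Phi^*\wt g=g$.

Finally, the torsion of $\nabla^+$ is $H(\cdot,\cdot,\cdot)^\sharp$. The connections
and the metrics agree, so $\Phi^*\wt H=H$.
\end{proof}

Propositions \ref{prop:bijection} and \ref{prop:isometry} prove Theorem
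\ref{thm:marked}. Together with Proposition \ref{prop:marked}, they prove Theorem
\ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:static}]
In a Lorentzian product $dt$ is parallel. By \eqref{eq:transport}, the time
coordinate of $E(\ell)$ is the $e_0$-component of $\int\ell$, and the same is true
of $\wt E(\ell)$. So $\Phi$ preserves $t$, by \eqref{eq:Phi}. The assumption on
$t_0$ ensures that the two diamonds contain the full slices $\{t=t_0/2\}$. The
restriction of $\Phi$ to these slices is an isometry from $N$ onto $\wt N$.
\end{proof}

\end{document}
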